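\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\one}{\mathbf 1}
\newcommand{\cL}{\mathcal L}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator*{\Res}{Res}

\begin{document}
\title[Self-similar solutions of the Boltzmann equation]{On the self-similar solutions of the Boltzmann equation for non-Maxwell molecules}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study self-similar solutions of the space-homogeneous elastic Boltzmann equation with a cutoff kernel of homogeneity $\gamma\ne0$. For hard potentials, $0<\gamma\le1$, we prove that there is a one-parameter family of such solutions, all of which blow up in finite time. Every profile has finite energy and a power-like tail, which we compute exactly and which carries a flux of energy from infinite velocities. For hard spheres in three dimensions the classification is complete: there is exactly one profile for each value of the parameter, and it attracts every weak solution whose energy diverges at the corresponding rate. For soft potentials, $-2\le\gamma<0$, we show that no nontrivial profile exists.
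\end{abstract}
\maketitle

\section*{Introduction}

The space-homogeneous Boltzmann equation
\begin{equation}\label{be}
\partial_tf=Q(f,f),\qquad v\in\R^d,\quad d\ge2,
\end{equation}
with a collision kernel of homogeneity $\gamma$ in the relative velocity, has a scaling symmetry. It is therefore natural to look for solutions of the form
\begin{equation}\label{ansatz}
f(t,v)=a(t)^{-d}F\big(v/a(t)\big).
\end{equation}
Substitution gives $a'=\kappa a^{1+\gamma}$ for a constant $\kappa$, together with the equation for the profile,
\begin{equation}\label{prof}
Q(F,F)+\kappa\operatorname{div}(vF)=0 .
\end{equation}
If $\kappa\neq0$, a solution of this form cannot have a finite, nonzero and constant energy.

For Maxwell molecules ($\gamma=0$), Bobylev and Cercignani \cite{BC1} used the Fourier transform to construct solutions \eqref{ansatz} with \emph{infinite} energy. These are now known to govern the large-time behavior of wide classes of infinite-energy solutions \cite{CK,MYZ}. In \cite{BC2} the same authors considered other power-law interactions, including hard spheres. They observed that self-similar solutions cease to exist at a finite time if $\gamma>0$, and are global forward in time, but not eternal, if $\gamma<0$. For such kernels the Fourier transform no longer simplifies \eqref{prof}. As far as we know, the existence of a nonnegative profile has been neither proved nor disproved for any $\gamma\ne0$. The existence results available for hard spheres concern inelastic collisions \cite{GPV,MM}, where the dissipation of energy balances a forcing or a drift. The recent singular solutions for very hard potentials \cite{JSWZZ} are space-inhomogeneous and rest on an implosion of the fluid equations.

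Our purpose is to settle this question for cutoff kernels. For hard potentials, profiles with infinite energy do not exist. However, for every $\kappa>0$ and every $E>0$ there is a profile with unit mass and \emph{finite} energy $E$, and every such profile satisfies
\[
F(|v|\ge R)\sim\frac{2\kappa E}{(2+\gamma)\Lambda}\,R^{-2-\gamma},\qquad R\to\infty,
\]
where $\Lambda$ is an explicit angular integral. For hard spheres in $\R^3$ we prove that the profile is determined by $\kappa$ and $E$, with no assumption of symmetry, and that
\[
F(v)\sim\frac{2\kappa E}{\pi}\,|v|^{-6}.
\]
We also prove that it describes the blow-up of every weak solution whose energy behaves like $(T-t)^{-2}$. For soft potentials the answer is negative: the only profile is the Dirac mass.

The solutions that we find do not conserve energy, although each collision does. The link between slowly decaying tails and the failure of conservation laws was noticed on solvable models in \cite{EHH}. For hard potentials, the energy of a weak solution cannot decrease \cite{MW,Lu}, and Wennberg \cite{We} and Lu and Wennberg \cite{LW} constructed weak solutions for which it increases. Our profiles belong to that class. Equation \eqref{prof} can also be read as the steady equation of an elastic gas with friction, kept in motion by energy arriving from $|v|=\infty$. It is in this sense an elastic counterpart of the cascade states proposed for granular gases in \cite{BM}.

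Section 1 fixes the weak formulation. In Section 2 we prove Povzner-type inequalities for a truncated energy, and in Section 3 we derive from them the finiteness of the energy and the tail law. Section 4 contains the existence results. Uniqueness and stability for hard spheres are proved in Section 5, and pointwise estimates in Section 6. Soft potentials are treated in Section 7.

\section{Preliminaries}

\subsection{The collision operator.}
Let $u=v-v_*$. For $\sigma\in S^{d-1}$ the post-collisional velocities are
\[
v'=\frac{v+v_*}2+\frac{|u|}2\sigma,\qquad v_*'=\frac{v+v_*}2-\frac{|u|}2\sigma .
\]
Let $\theta$ be the angle between $u$ and $\sigma$, and write $c=\cos(\theta/2)$, $s=\sin(\theta/2)$. Then
\begin{equation}\label{geom}
|v'|^2+|v_*'|^2=|v|^2+|v_*|^2,\qquad |v'-v_*|=c|u|,\qquad |v_*'-v_*|=s|u|.
\end{equation}
The kernel is $|u|^\gamma b(\cos\theta)$, where $b\ge0$ and $\int b\,d\sigma=1$. Until Section 7 we assume $0<\gamma\le1$. By \emph{hard spheres} we mean $d=3$, $\gamma=1$, $b=1/(4\pi)$.

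For a measure $F$ we write $\ip F\ph=\int\ph\,dF$ and $M_p=\ip F{|v|^p}$, and we call $E(F)=M_2$ the energy. With the usual abbreviations $\ph'=\ph(v')$, etc., set
\[
L\ph(v,v_*)=\frac{|u|^\gamma}2\int(\ph'+\ph_*'-\ph-\ph_*)\,b\,d\sigma,
\qquad \ip{Q(F,F)}\ph=\iint L\ph\,dF\,dF .
\]
The function $L\ph$ is continuous if $\ph$ is, and it vanishes if $\ph$ is affine or $\ph=|v|^2$. If $F$ is a probability measure with $M_\gamma<\infty$, then $Q(F,F)=Q^+-\nu F$, where $Q^+$ is a finite positive measure and $\nu=F*|\cdot|^\gamma$.

\subsection{Weak solutions and profiles.}
A \emph{weak solution} of \eqref{be} is a family of probability measures $f_t$, with locally bounded energy, such that
\[
\ip{f_t-f_\tau}\ph=\int_\tau^t\ip{Q(f_{t'},f_{t'})}\ph\,dt'
\]
for all continuous $\ph$ with compact support. Since $1+\gamma\le2$, the identity extends to all $\ph$ of at most linear growth. In particular, the mean velocity is conserved.

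A \emph{profile} with parameter $\kappa$ is a probability measure $F$ such that $M_\gamma<\infty$ and
\begin{equation}\label{wprof}
\ip{Q(F,F)}\ph=\kappa\ip F{v\cdot\nabla\ph}\qquad\text{for all }\ph\in C^1_c(\R^d).
\end{equation}
It is \emph{nontrivial} if $\kappa\ne0$ and $F\ne\delta_0$. Finite energy is not part of the definition. If $\kappa>0$ and $E(F)<\infty$, then \eqref{ansatz} with
\[
a(t)=\big(\gamma\kappa(T-t)\big)^{-1/\gamma}
\]
is a weak solution on $(-\infty,T)$. Up to dilations, the pair $(\kappa,E)$ reduces to the single parameter $\kappa E^{-\gamma/2}$.

\section{Moment inequalities}

Povzner's inequalities \cite{Po} express that collisions damp convex functions of $|v|^2$. We need the reverse effect on concave functions, which was used in \cite{MW,Lu} to prove the monotonicity of the energy. We keep track of the favorable term. For a probability measure $F$ with $M_\gamma<\infty$ and for $R>0$, set
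\[
\ph_R(v)=\min(|v|^2,R^2),\qquad \eta(R)=R^{-2}\ip F{\ph_R},\qquad
\Theta(R)=R^2\int_{|v|\ge R}|v|^\gamma\,dF .
\]
Notice that $\eta(R)$ decreases to $0$ as $R\to\infty$, and that $\Theta(R)\le M_\gamma R^2$.

\begin{lemma}\label{povz}
For every $R>0$,
\begin{equation}\label{povz1}
\ip{Q(F,F)}{\ph_R}\ge-8\eta(R)\,\Theta(R/2).
\end{equation}
Further, there is $\delta>0$, depending only on $b$ and $d$, such that $\eta(R)\le\delta^2/64$ implies
\begin{equation}\label{povz2}
\Theta(2R)\le4\delta^{-2}\ip{Q(F,F)}{\ph_R}+\tfrac12\Theta(R/2).
\end{equation}
\end{lemma}

\begin{proof}
Let $|v_*|\le|v|$, and let $D=\ph_R(v')+\ph_R(v_*')-\ph_R(v)-\ph_R(v_*)$. If $|v|<R/2$, then $D=0$. In all cases
\[
\ph_R(v')+\ph_R(v_*')\ge\min(|v|^2+|v_*|^2,R^2)\ge\ph_R(v),
\]
so $D\ge-\ph_R(v_*)$. Hence $L\ph_R\ge-|v|^\gamma\ph_R(v_*)\one_{|v|\ge R/2}$. Adding the symmetric region and integrating, we get \eqref{povz1}.

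Choose $\delta\le1/4$ such that the set $\{\sigma:\min(c,s)\ge4\delta\}$ has measure at least $1/2$ for $b\,d\sigma$. Suppose that $|v|\ge2R$ and $|v_*|\le\delta R$, so that $|u|\ge|v|/2\ge R$. For $\sigma$ in the above set, \eqref{geom} shows that both $|v'|$ and $|v_*'|$ are at least $3\delta R$, and that one of them exceeds $R$. Thus $D\ge8\delta^2R^2$ on this set, while $D\ge-\delta^2R^2$ outside it. Therefore $L\ph_R\ge\frac34\delta^2R^2|v|^\gamma$ for such pairs, and
\[
\ip{Q(F,F)}{\ph_R}\ge\tfrac38\delta^2F(|v|\le\delta R)\,\Theta(2R)-8\eta(R)\,\Theta(R/2).
\]
If $\eta(R)\le\delta^2/64$, then $F(|v|\le\delta R)\ge1-\eta(R)/\delta^2\ge2/3$, and \eqref{povz2} follows.
\end{proof}

We shall use \eqref{povz2} through the following remark.

\begin{lemma}\label{iter}
Let $0\le\Theta(R)\le mR^2$ for all $R>0$. Assume that $\Theta(2R)\le A(R)+\frac12\Theta(R/2)$ for $R\ge R_0$, where $A\ge0$ is nondecreasing. Then $\Theta(R)\le4mR_0^2+2A(R)$ for all $R>0$.
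\end{lemma}

\begin{proof}
The number $S=\sup_{r\le R}\Theta(r)$ is finite, and it satisfies $S\le\max\{4mR_0^2,\ A(R)+S/2\}$.
\end{proof}

The next lemma says that a fast particle sees the rest of the gas as being at rest. Define
\[
\omega(r)=\int\big[\min(c^2r^2,1)+\min(s^2r^2,1)-\min(r^2,1)\big]\,b\,d\sigma .
\]
This function is continuous, vanishes for $r\le1$, and satisfies $0\le\omega\le1$.

\begin{lemma}\label{asym}
If $M_1<\infty$, then
\[
\Big|\ip{Q(F,F)}{\ph_R}-\int R^2|v|^\gamma\omega(|v|/R)\,dF\Big|\le\frac{CM_1\Theta(R/2)}R .
\]
\end{lemma}

\begin{proof}
We have $2L\ph_R(v,0)=R^2|v|^\gamma\omega(|v|/R)$. It is therefore enough to show that, for $|v_*|\le|v|$,
\begin{equation}\label{err}
|L\ph_R(v,v_*)-L\ph_R(v,0)-L\ph_R(v_*,0)|\le CR|v_*||v|^\gamma\one_{|v|\ge R/2}.
\end{equation}
All three terms vanish if $|v|<R/2$, so let $|v|\ge R/2$. By \eqref{geom}, the numbers $|v'|$ and $|v_*'|$ differ from $c|v|$ and $s|v|$ by at most $2|v_*|$. Since $\ph_R$ is radial and $2R$-Lipschitz, and $\ph_R(v_*)\le R|v_*|$, the angular integrals in $L\ph_R(v,v_*)$ and $L\ph_R(v,0)$ differ by at most $9R|v_*|$. Moreover,
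\[
R^2\big||u|^\gamma-|v|^\gamma\big|\le R^2|v|^{\gamma-1}|v_*|\le2R|v_*||v|^\gamma .
\]
Finally, $|L\ph_R(v_*,0)|\le R^2|v_*|^\gamma\one_{|v_*|>R}\le R|v_*||v|^\gamma$. These bounds give \eqref{err}.
\end{proof}

\section{A priori estimates: energy and tails}

Set
\[
\Lambda=-\int(c^2\log c+s^2\log s)\,b\,d\sigma\in(0,\infty).
\]
For hard spheres $c^2$ is uniformly distributed on $[0,1]$, and $\Lambda=1/4$.

\begin{theorem}\label{tail}
Let $F$ be a nontrivial profile. Then $\kappa>0$, the energy $E=E(F)$ is finite, the mean velocity is zero, and
\begin{equation}\label{taillaw}
\lim_{R\to\infty}R^{2+\gamma}F(|v|\ge R)=\frac{2\kappa E}{(2+\gamma)\Lambda}.
\end{equation}
\end{theorem}

A related statement, that bounds on moments of order less than $2$ force a solution of \eqref{be} to have finite energy, appears in \cite{MW}. For \eqref{taillaw} we use Wiener's second Tauberian theorem \cite{Wi}, \cite[Chapter II]{Ko}, in the following form. Let $\mathcal W$ be the class of continuous functions $g$ on $\R$ with $\sum_{j\in\mathbb Z}\max_{[j,j+1]}|g|<\infty$. Let $\mu$ be a positive measure with $\sup_y\mu([y,y+1])<\infty$. Suppose that $k\in\mathcal W$ has a Fourier transform without real zeros, and that $\int k(x-y)\,\mu(dx)\to\ell\int k$ as $y\to+\infty$. Then $\int g(x-y)\,\mu(dx)\to\ell\int g$ for every $g\in\mathcal W$.

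\begin{proof}[Proof of Theorem \ref{tail}]
Let $E_R=\int_{|v|<R}|v|^2dF$. Inserting mollifications of $\ph_R-R^2$ in \eqref{wprof}, we find
\begin{equation}\label{flux}
\ip{Q(F,F)}{\ph_R}=2\kappa E_R
\end{equation}
whenever $F(|v|=R)=0$. The left-hand side is continuous in $R$ and $E_R$ is monotone, so \eqref{flux} holds for all $R$. Lemmas \ref{povz} and \ref{iter} now give $\Theta(R)\le C(1+E_R)$, with $C$ depending on $F$ and $\kappa$. Hence
\[
E_{2R}-E_R\le4R^{-\gamma}\Theta(R)\le4CR^{-\gamma}(1+E_R).
\]
Since $\prod_{j\ge0}(1+4C2^{-j\gamma})<\infty$, the energy is finite, and then $\Theta$ is bounded. By dominated convergence we may take $\ph=v_i$ in \eqref{wprof}, which shows that the mean velocity is zero.

Let $\mu$ be the image of $|v|^{2+\gamma}F$ under the map $v\mapsto\log|v|$, and let $k(x)=e^{-2x}\omega(e^x)$. Then $k\in\mathcal W$ and $\mu([y,y+1])\le e^2\Theta(e^y)$. By \eqref{flux} and Lemma \ref{asym},
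\[
\lim_{y\to+\infty}\int k(x-y)\,\mu(dx)=2\kappa E .
\]
As $k\ge0$, $E>0$ and $\kappa\ne0$, we conclude that $\kappa>0$.

It remains to compute the Fourier transform of $k$. For $0<\re z<2$ we have $\int_0^\infty\min(r^2,1)r^{-z-1}dr=2/(z(2-z))$. Consequently
\[
\int_0^\infty\omega(r)r^{-z-1}dr=\frac{2\lambda(z)}{z(z-2)},\qquad
\lambda(z)=1-\int(c^z+s^z)\,b\,d\sigma,
\]
and this identity extends analytically to $\re z>0$. At $z=2+it$ its left-hand side is $\int k(x)e^{-itx}dx$. For $t=0$ the value is $\lambda'(2)=\Lambda$. For $t\ne0$,
\[
\re\lambda(2+it)=\int\big[c^2(1-\cos(t\log c))+s^2(1-\cos(t\log s))\big]b\,d\sigma>0,
\]
because the bracket vanishes only for countably many $\theta$. Thus Wiener's theorem applies with $\ell=2\kappa E/\Lambda$. Approximating $g(x)=e^{-(2+\gamma)x}\one_{x\ge0}$ from above and from below by functions in $\mathcal W$, we obtain \eqref{taillaw}.
\end{proof}

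\section{Existence}

\begin{theorem}\label{exist}
For every $\kappa>0$ and $E>0$ there is a radially symmetric profile with parameter $\kappa$ and energy $E$.
\end{theorem}

We shall also need solutions of the Cauchy problem with a prescribed growth of energy. The next statement is in the spirit of \cite{We,LW}; we prove it in the form required below.

\begin{proposition}\label{cauchy}
Let $f_0$ be a probability measure with zero mean and $M_4<\infty$. Let $e\in C^1([0,T))$ be nondecreasing, with $e(0)=E(f_0)$. Then there is a weak solution on $[0,T)$ with datum $f_0$ and $E(f_t)=e(t)$.
\end{proposition}

In both proofs we inject particles at a large speed $\rho$, and then let $\rho\to\infty$ while the injected power is held fixed. The truncation of the kernel and the fixed point argument are of the type used in \cite[Section 5]{GPV} for the heated inelastic gas. We denote by $\Sigma_\rho$ the uniform probability measure on the sphere $|v|=\rho$, and by $Q_n$ the operator with $|u|^\gamma$ replaced by $\min(|u|^\gamma,n)$. Since $|v'|^4+|v_*'|^4\le(|v|^2+|v_*|^2)^2$, every probability measure $g$ with $M_4<\infty$ satisfies
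\begin{equation}\label{m4}
\ip{Q_n(g,g)}{|v|^4}\le\min\big\{nM_2^2,\ 2M_2M_{2+\gamma}\big\}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{exist}]
Fix $\rho$ with $\rho^2\ge2E$, and set $\eps=2\kappa E/(\rho^2-E)\le2\kappa$. We first solve
\begin{equation}\label{approx}
Q_n(F,F)+\kappa\operatorname{div}(vF)+\eps(\Sigma_\rho-F)=0 .
\end{equation}
If $g$ is a probability measure, then so is $Pg=(Q_n(g,g)+ng+\eps\Sigma_\rho)/(n+\eps)$. Define the probability measure $\mathcal Tg$ by
\[
\ip{\mathcal Tg}\ph=(n+\eps)\int_0^\infty e^{-(n+\eps)t}\ip{Pg}{\ph(e^{-\kappa t}\,\cdot\,)}\,dt .
\]
An integration by parts gives $(n+\eps)\ip{Pg-\mathcal Tg}\ph=\kappa\ip{\mathcal Tg}{v\cdot\nabla\ph}$. So the fixed points of $\mathcal T$ solve \eqref{approx}. Moreover,
\[
M_p(\mathcal Tg)=\frac{n+\eps}{n+\eps+p\kappa}\,M_p(Pg).
\]

Let $\mathcal B$ be the set of radial probability measures with $M_2=E$ and $M_4\le B$, where $B=E^2+(nE^2+\eps\rho^4)/(4\kappa)$. This set is nonempty, convex and weakly compact, and $\mathcal T$ is weakly continuous on it. For $g\in\mathcal B$, the choice of $\eps$ and \eqref{m4} give
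\[
M_2(\mathcal Tg)=\frac{nE+\eps\rho^2}{n+\eps+2\kappa}=E,\qquad
M_4(\mathcal Tg)\le\frac{nE^2+nB+\eps\rho^4}{n+\eps+4\kappa}\le B .
\]
By the Schauder--Tychonoff theorem, $\mathcal T$ has a fixed point in $\mathcal B$.

At the fixed point, the second bound in \eqref{m4} yields
\[
4\kappa M_4\le2E\,M_4^{(2+\gamma)/4}+\eps\rho^4 .
\]
Hence $M_4$ is bounded independently of $n$. Letting $n\to\infty$ along a subsequence, we obtain a radial probability measure $F_\rho$ with energy $E$ which solves \eqref{approx} with $Q$ in place of $Q_n$.

We now let $\rho\to\infty$. The point is to show that no energy is lost in this limit. Testing with $\ph_R$ as in \eqref{flux}, and dropping the term $-\eps\ip{\Sigma_\rho}{\ph_R}\le0$, we get
\[
\ip{Q(F_\rho,F_\rho)}{\ph_R}\le2\kappa E+\eps E\le4\kappa E .
\]
For $F_\rho$ we have $\eta(R)\le E/R^2$ and $M_\gamma\le E^{\gamma/2}$. Thus Lemmas \ref{povz} and \ref{iter} bound $\Theta$ uniformly in $R$ and $\rho$, which implies
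\[
F_\rho(|v|\ge R)\le CR^{-2-\gamma}.
\]
In particular, $|v|^2$ is uniformly integrable. A subsequence of $F_\rho$ converges weakly to a radial probability measure $F$ with energy $E$. For $\ph\in C_c^1$ the function $L\ph$ is continuous and $O(|u|^\gamma)$, while the source term has total variation at most $2\eps\to0$. Therefore $F$ satisfies \eqref{wprof}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{cauchy}]
Fix $t_1<T$ and take $\rho^2>2e(t_1)$. On $[0,t_1]$ we solve
\[
\partial_tf=Q_n(f,f)+\eps(t)(\Sigma_\rho-f),\qquad \eps=\frac{e'}{\rho^2-e}.
\]
The kernel is bounded, so Picard iteration gives a solution in the probability measures with finite fourth moment. Its energy satisfies $E'=\eps(\rho^2-E)$, and hence equals $e(t)$. By \eqref{m4}, $M_4'\le C_\rho(1+M_4)$ uniformly in $n$. The solutions are uniformly Lipschitz in time for the total variation norm. By the Arzel\`a--Ascoli theorem we may let $n\to\infty$, and obtain a solution $f^\rho$ with the full kernel and with energy $e(t)$.

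Since $\eps e\le e'$, we have
\[
\int_0^{t_1}\ip{Q(f^\rho,f^\rho)}{\ph_R}\,dt\le e(t_1)+\int_0^{t_1}\eps e\,dt\le2e(t_1).
\]
We integrate \eqref{povz2} in time and apply Lemma \ref{iter} to $\int_0^{t_1}\Theta\,dt$. This gives $\int_0^{t_1}f^\rho_t(|v|\ge R)\,dt\le CR^{-2-\gamma}$, uniformly in $\rho$. A diagonal subsequence, as $\rho\to\infty$ and $t_1\to T$, therefore converges to a weak solution $f$ with $E(f_t)=e(t)$ for almost every $t$. Finally, \eqref{povz1} gives $\ip{Q(f_t,f_t)}{\ph_R}\ge-8E(f_t)^2R^{\gamma-2}$. Letting $R\to\infty$, we see that $E(f_t)$ is nondecreasing. So it equals $e(t)$ for every $t$.
\end{proof}

\section{Uniqueness and stability for hard spheres}

Throughout this section we consider hard spheres. If $f$ and $g$ are probability measures with finite energy and the same mean, we set
\[
\|f-g\|^2=\frac{12}{\pi^2}\int_{\R^3}\frac{|\hat f(\xi)-\hat g(\xi)|^2}{|\xi|^6}\,d\xi<\infty .
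\]
Dilating both measures by a factor $a$ multiplies this quantity by $a^3$.

\begin{theorem}\label{uniq}
For every $\kappa>0$ and $E>0$ there is exactly one profile with parameter $\kappa$ and energy $E$. In particular, every nontrivial profile is radially symmetric.
\end{theorem}

\begin{theorem}\label{stab}
Let $f$ be a weak solution on $[0,T)$ with zero mean, such that $(T-t)^2E(f_t)\to E\in(0,\infty)$ as $t\to T$. Let $\tilde f_t$ be the image of $f_t$ under $v\mapsto(T-t)v$, and let $F$ be the profile with $\kappa=1$ and energy $E$. Then
\[
\|\tilde f_t-F\|\to0\qquad\text{as }t\to T,
\]
and $\tilde f_t\to F$ weakly. If $E(f_t)-E(T-t)^{-2}$ is bounded, then $\|\tilde f_t-F\|=O((T-t)^{3/2})$.
\end{theorem}

By Proposition \ref{cauchy}, the last hypothesis is satisfied by some weak solution for every $T$, every $E$, and every centered datum with a finite fourth moment.

Distances defined through the Fourier transform are classical for Maxwell molecules \cite{TV}. Here we work with a quadratic one and represent it by a kernel. We then use the Mellin transform and spherical harmonics, as is customary in the study of Kolmogorov spectra \cite{BZ}.

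\subsection{A quadratic inequality.}
Let
\[
K(v,w)=|v-w|^3-|v|^3-|w|^3+3(|v|+|w|)\,v\cdot w .
\]
Taylor's formula gives
\begin{equation}\label{Kbd}
|K(v,w)|\le C|v||w|\min(|v|,|w|).
\end{equation}
From the identity $|x|^3=\frac{12}{\pi^2}\int\big(\cos(\xi\cdot x)-1+\frac12(\xi\cdot x)^2\big)|\xi|^{-6}d\xi$ and its gradient in $x$, we find
\[
K(v,w)=\frac{12}{\pi^2}\int(e^{i\xi\cdot v}-1-i\xi\cdot v)(e^{-i\xi\cdot w}-1+i\xi\cdot w)\frac{d\xi}{|\xi|^6}.
\]
Therefore $\|h\|^2=\iint K\,dh\,dh$ for $h=f-g$.

Let $\cL\ph(v)=2L\ph(v,0)$ be the operator describing collisions with a particle at rest. When it is applied to $K$, it acts on the first variable.

\begin{lemma}\label{quad}
For every signed measure $h$ with $\int(1+|v|^2)\,d|h|<\infty$,
\[
\iint\cL K(v,w)\,dh(v)\,dh(w)\le\frac13\Big(\int|v|^2\,dh\Big)^2 .
\]
\end{lemma}

\begin{proof}
The function $\cL K$ vanishes if $v=0$ or $w=0$. For $v,w\ne0$ set
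\[
J(v,w)=-\frac{\cL K(v,w)}{|v|^2|w|^2}.
\]
It is continuous, bounded by \eqref{Kbd}, and invariant under rotations and dilations. It is enough to prove that
\begin{equation}\label{psd}
\tfrac12\big(J(v,w)+J(w,v)\big)+\tfrac13
\end{equation}
is a positive semidefinite kernel, since we can then integrate it against $|v|^2h\otimes|w|^2h$.

Let $P_l$ be the Legendre polynomials, $\hat v=v/|v|$, and $x=\log(|v|/|w|)$. We consider the Legendre expansions
\[
K\sim\sum_l(2l+1)K_l(|v|,|w|)P_l(\hat v\cdot\hat w),\qquad
J\sim\sum_l(2l+1)J_l(x)P_l(\hat v\cdot\hat w).
\]
Each kernel $P_l(\hat v\cdot\hat w)$ is positive semidefinite, and the Legendre series of a continuous function is Abel summable to it. So it suffices to show that the even part of $J_l$, increased by $1/3$ when $l=0$, is a positive definite function of $x$.

\smallskip
\emph{Step 1: a formula for $J_l$.} On $\R^3\setminus\{0\}$ we have $\Delta_v^3K=-96\pi\delta_w$. Also $\Delta^3(|v|^zP_l)=-|v|^{z-6}P_l/m_l(z)$, where
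\[
m_l(z)=\frac1{(l-z)(l+2-z)(l+4-z)(l+z-3)(l+z-1)(l+z+1)} .
\]
Thus $m_l(r\partial_r)^{-1}K_l(r,1)=24\,\delta(r-1)$ on $(0,\infty)$. By \eqref{Kbd}, the Mellin transform $\int_0^\infty K_l(r,1)r^{-z-1}dr$ converges for $1<\re z<2$, and by the last equation it equals $24m_l(z)$. Hence
\[
K_l(r,r_*)=\frac{24}{2\pi i}\int_{\re z=3/2}m_l(z)\,r^zr_*^{3-z}\,dz .
\]

When $v_*=0$, each of $v'$ and $v_*'$ is uniformly distributed on the sphere with diameter $[0,v]$. A point of this sphere has modulus $c|v|$ and makes the angle $\arccos c$ with $v$, where $c$ has density $2c$ on $[0,1]$. By the addition theorem for $P_l$, if $\re z>0$ then
\[
\cL(|v|^zP_l)=-\lambda_l(z)|v|^{z+1}P_l,\qquad
\lambda_l(z)=1-4A_l(z+1),
\]
where $A_l(\zeta)=\int_0^1c^\zeta P_l(c)\,dc$. It follows that
\[
J_l(x)=\frac{24}{2\pi i}\int_{\re z=3/2}m_l(z)\lambda_l(z)\,e^{(z-1)x}\,dz .
\]
In the strip $1\le\re z\le3/2$ the product $m_l\lambda_l$ is $O(|z|^{-6})$ at infinity. Its only possible singularity there is a simple pole at $z=1$, for $l\le2$. We move the contour to $\re z=1$, indenting it to the right of this point, and obtain
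\begin{equation}\label{even}
\frac{J_l(x)+J_l(-x)}2=\frac{12}\pi\int_\R\re\,(m_l\lambda_l)(1+it)\cos(tx)\,dt+12\Res_{z=1}(m_l\lambda_l).
\end{equation}

\smallskip
\emph{Step 2: the modes $l\le2$.} The classical formula \cite[7.126]{GR}
\[
A_l(\zeta)=\frac{\sqrt\pi\,2^{-\zeta-1}\Gamma(\zeta+1)}{\Gamma\big(1+\frac{\zeta-l}2\big)\Gamma\big(\frac{\zeta+l+3}2\big)}
\]
gives
\begin{equation}\label{rec}
A_0=\frac1{\zeta+1},\qquad A_1=\frac1{\zeta+2},\qquad A_{l+2}=\frac{\zeta-l}{\zeta+l+3}\,A_l .
\end{equation}
In particular,
\[
\lambda_0=\frac{z-2}{z+2},\qquad\lambda_1=\frac{z-1}{z+3},\qquad\lambda_2=\frac{z^2+2z+4}{(z+2)(z+4)} .
\]
The last term of \eqref{even} equals $-1/3$, $0$ and $7/150$ for $l=0,1,2$. With $\Pi=(1+t^2)(4+t^2)(9+t^2)$, the real parts of $m_l\lambda_l$ at $z=1+it$ are, respectively,
\[
\frac1\Pi,\qquad\frac{6+t^2}{(16+t^2)\,\Pi},\qquad\frac{46+11t^2+t^4}{(16+t^2)(25+t^2)\,\Pi}.
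\]
All three are positive.

\smallskip
\emph{Step 3: the modes $l\ge3$.} By symmetry we may assume $t\ge0$. Let $\alpha_j=\arctan(t/j)$. The argument of $1/m_l(1+it)$ is
\[
\alpha_{l-2}-\alpha_{l-1}+\alpha_l-\alpha_{l+1}+\alpha_{l+2}-\alpha_{l+3},
\]
which lies between $0$ and $\alpha_{l-2}-\alpha_{l+3}$. For $j<j'$ we have $\sin(\alpha_j-\alpha_{j'})\le(j'-j)/(j'+j)$. Therefore $|\arg m_l(1+it)|\le\arcsin(5/7)$.

On the other hand,
\[
|A_2(2+it)|^2=\frac{4+t^2}{(9+t^2)(25+t^2)}\le\frac1{36},\qquad
|A_3(2+it)|^2=\frac{1+t^2}{(16+t^2)(36+t^2)}\le\frac1{36}.
\]
By \eqref{rec}, $|A_l(2+it)|\le1/6$ for all $l\ge2$. Hence $|\arg\lambda_l(1+it)|\le\arcsin(2/3)$. Since $(5/7)^2+(2/3)^2<1$, the two angles add up to less than $\pi/2$. So $\re(m_l\lambda_l)>0$ on the line $\re z=1$.

\smallskip
We have shown that the integral in \eqref{even} is a positive definite function of $x$ for every $l$, and that the only negative constant is $-1/3$, for $l=0$. Thus the kernel \eqref{psd} is positive semidefinite.
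\end{proof}

\subsection{Comparison of two solutions.}

\begin{proposition}\label{comp}
If $f$ and $g$ are weak solutions with the same mean, then for $\tau<t$
\[
\|f_t-g_t\|^2\le\|f_\tau-g_\tau\|^2+\frac23\int_\tau^t\big(E(f_{t'})-E(g_{t'})\big)^2\,dt' .
\]
\end{proposition}

\begin{proof}
Let $h=f-g$, $H=(f+g)/2$, and $U_t(v)=\int K(v,w)\,dh_t(w)$. By \eqref{Kbd}, $|U_t(v)|\le C|v|$ locally uniformly in time. For fixed $v$ the function $K(v,\cdot)$ has linear growth, so $U_t(v)$ is continuous in $t$. We have
\[
\|h_t\|^2-\|h_\tau\|^2=\ip{h_t-h_\tau}{U_t+U_\tau},
\]
and the right-hand side can be expressed by the weak formulation. Summing over finer and finer partitions and using dominated convergence, we see that $\|h_t\|^2$ is absolutely continuous, with
\[
\frac d{dt}\|h\|^2=2\ip{Q(f,f)-Q(g,g)}U=2\int\Big(\int2LU(v,v_*)\,dh(v)\Big)dH(v_*).
\]

Fix $v_*$. Let $h^*$ be the image of $h$ under $v\mapsto v-v_*$, and let $U^*=\int K(\cdot,w)\,dh^*(w)$. Because $h$ has zero mass and zero first moment, the function $U(\cdot+v_*)-U^*$ is affine, and $\int|v|^2dh^*=E(f)-E(g)$. Since $\cL$ annihilates affine functions, Lemma \ref{quad} gives
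\[
\int2LU(v,v_*)\,dh(v)=\int\cL U^*\,dh^*\le\frac13\big(E(f)-E(g)\big)^2 .
\]
It remains to integrate with respect to $H$ and to time.
\end{proof}

\begin{proof}[Proof of Theorem \ref{uniq}]
Existence is given by Theorem \ref{exist}. Let $F$ and $G$ be profiles with the same $\kappa$ and $E$. By Theorem \ref{tail} they have zero mean. The corresponding self-similar solutions, with $a(t)=(\kappa(T-t))^{-1}$, have equal energies at all times. By Proposition \ref{comp}, the function $a(t)^3\|F-G\|^2$ is nonincreasing. Since $a$ is strictly increasing, $F=G$. The last assertion follows from Theorems \ref{tail} and \ref{exist}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{stab}]
We compare $f$ with the self-similar solution that has profile $F$ and blows up at time $T$. Proposition \ref{comp} and scaling give
\[
\|\tilde f_t-F\|^2\le(T-t)^3\Big(C+\frac23\int_0^t\Big(E(f_\tau)-\frac E{(T-\tau)^2}\Big)^2d\tau\Big).
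\]
The integrand is $o((T-\tau)^{-4})$, so the right-hand side tends to zero. If the integrand is bounded, the right-hand side is $O((T-t)^3)$. The measures $\tilde f_t$ have bounded energy and are therefore tight. By Fatou's lemma, any weak limit has the same Fourier transform as $F$.
\end{proof}

\section{Pointwise estimates}

So far the profiles are only known to be measures. We now show that the radial ones are functions, and we sharpen the tail law for hard spheres.

\begin{theorem}\label{point}
A nontrivial radial profile has a density which is continuous on $\R^d\setminus\{0\}$. If $b$ is bounded, this density belongs to $L^p(\R^d)$ for some $p>1$, and so it has finite entropy. For hard spheres,
\[
\lim_{|v|\to\infty}|v|^6F(v)=\frac{2\kappa E}\pi .
\]
\end{theorem}

\begin{proof}
Test \eqref{wprof} with $\chi(v/r)$, where $\chi\in C_c^1$ and $\chi(0)=1$, and let $r\to0$. This gives $M_\gamma F(\{0\})=Q^+(\{0\})$. For $u\ne0$ at most two values of $\sigma$ produce a zero velocity, so $Q^+(\{0\})=0$. Hence $F(\{0\})=0$.

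Let $q$ and $q^+$ be the images of $F$ and $Q^+$ under $v\mapsto|v|$. In the sense of distributions on $(0,\infty)$,
\begin{equation}\label{ode}
\kappa(rq)'=\nu q-q^+ .
\end{equation}
The right-hand side is a finite measure. Thus $rq$ is a function of bounded variation, and $F$ has a density. Since $q$ is integrable, $rq$ tends to zero at $0$ and at $\infty$. If $v\ne\pm v_*$, then $|v'|^2$ and $|v_*'|^2$ are nonconstant affine functions of $\sigma$. Therefore $q^+$ has no atoms, and $rq$ is continuous.

Assume that $b$ is bounded. The set of $\sigma$ for which $|v'|<r$ or $|v_*'|<r$ has measure at most $C\min\{1,(r/|u|)^{d-1}\}\le C(r/|u|)^\gamma$. Hence $Q^+(|v|<r)\le Cr^\gamma$. Also $|\nu(v)-M_\gamma|\le|v|^\gamma$. Integrating \eqref{ode}, we find for $\Phi(r)=F(|v|<r)$ that
\[
\kappa r\Phi'=M_\gamma\Phi+O(r^\gamma).
\]
We multiply by $r^{-1-M_\gamma/\kappa}$ and integrate from $r$ to $1$. It follows that $\Phi$, and then $r\Phi'$, are $O(r^\alpha)$ as $r\to0$, for every $0<\alpha<\min(\gamma,M_\gamma/\kappa)$. So $F=O(|v|^{\alpha-d})$ near the origin. Away from the origin $F$ is bounded, and the $L^p$ bound follows.

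For hard spheres we use the radial form of the gain term, which goes back to Carleman \cite{Ca}:
\begin{equation}\label{carl}
q^+(r)=2r\iint_{r_1^2+r_2^2>r^2}\frac{\min(r_1,r_2,r,r_3)}{r_1r_2}\,q(r_1)q(r_2)\,dr_1dr_2,
\end{equation}
where $r_3^2=r_1^2+r_2^2-r^2$. To verify it, fix $|v|=r_1$ and $|v_*|=r_2$, and let $W=|v+v_*|$. Then $W$ has density $W/(2r_1r_2)$ on $[|r_1-r_2|,r_1+r_2]$. Given $W$, the variable $|v'|^2$ has density $1/(|u|W)$ at $r^2$ if $|r-r_3|\le W\le r+r_3$, and zero otherwise. The two intervals for $W$ are nested, and the shorter one has length $2\min(r_1,r_2,r,r_3)$.

By Theorem \ref{tail}, $F(|v|\ge r)\sim Ar^{-3}$ with $A=8\kappa E/3$. In \eqref{carl} we may restrict the integral to $r_2\le r_1$ and double it. On the part where $r_1\ge r$, the minimum equals $\min(r_2,r)$. The contribution of this part is therefore
\[
(1+o(1))\,4r\int_r^\infty\frac{q(r_1)}{r_1}\,dr_1\sim3Ar^{-3}.
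\]
The contribution of the part where $r_1<r$ is at most
\[
4\sqrt2\int_0^\infty F\Big(\max\{r^2/2,\ r^2-r_2^2\}\le|v|^2<r^2\Big)\,q(r_2)\,dr_2,
\]
which is $o(r^{-3})$ by the tail law and dominated convergence. Thus $q^+(r)\sim3Ar^{-3}$.

Finally, solving \eqref{ode} from infinity, we have
\[
rq(r)=\frac1\kappa\int_r^\infty q^+(r')\exp\Big(-\int_r^{r'}\frac{\nu(y)}{\kappa y}\,dy\Big)dr' .
\]
Since $F$ has zero mean, $y\le\nu(y)\le y+M_1$. By dominated convergence, $r^4q(r)\to3A$. The result follows because $F=q/(4\pi r^2)$.
\end{proof}

\section{Nonexistence for soft potentials}

Now let $\gamma<0$. For $\ph\in C_c^2$ we have $|L\ph|\le C|u|^\gamma\min(|u|^2,1)$, and we set $L\ph=0$ when $u=0$. Thus $\ip{Q(F,F)}\ph$ is defined for every probability measure $F$ if $\gamma\ge-2$. It is also defined for $-d<\gamma<-2$ if $F$ has a bounded density. No moment condition is needed.

\begin{theorem}\label{soft}
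Let $-2\le\gamma<0$ and $\kappa\ne0$. The only probability measure that satisfies \eqref{wprof} for all $\ph\in C_c^2$ is $\delta_0$. If $-d<\gamma<-2$ and $\kappa\ne0$, no bounded probability density satisfies it.
\end{theorem}

\begin{proof}
Let $\psi$ be smooth and nondecreasing, with $\psi(x)=x$ on $[0,1]$ and $\psi$ constant on $[2,\infty)$. For $R\ge1$ take $\ph=R^2\psi(|v|^2/R^2)$, which differs from a function in $C_c^2$ by a constant. The pairs $(v,v_*)$ and $(v',v_*')$ have the same midpoint, so
\[
|\ph'+\ph_*'-\ph-\ph_*|\le C\min(|u|^2,R^2),
\]
with $C$ independent of $R$. The left-hand side vanishes unless $\max(|v|,|v_*|)>R/2$.

Put $\Psi(R)=F(|v|>R)$ and $\beta=\min(|\gamma|,2)$. If $\gamma\ge-2$, then $|u|^\gamma\min(|u|^2,R^2)\le R^{2+\gamma}$. If $\gamma<-2$ and $F$ is bounded, then $\int|u|^{2+\gamma}dF(v_*)\le C$. In both cases
\[
|\ip{Q(F,F)}\ph|\le CR^{2-\beta}\Psi(R/2).
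\]
On the other hand,
\[
\ip F{v\cdot\nabla\ph}\ge2\int_{|v|\le R}|v|^2\,dF\ge\frac{R^2}2\big(\Psi(R/2)-\Psi(R)\big).
\]
Hence $\Psi(R)\ge(1-CR^{-\beta})\Psi(R/2)$. For $R_1$ large enough, iteration gives $\Psi(2^jR_1)\ge\Psi(R_1)/2$ for all $j\ge0$. Since $\Psi$ tends to zero, $\Psi(R_1)=0$. Taking $R=2R_1$ in the two displayed estimates, we obtain $\int|v|^2dF=0$.
\end{proof}

\section{Concluding remarks}

Together with \cite{BC1}, the above results show that, for cutoff kernels with $-2\le\gamma\le1$, self-similar solutions depend on the sign of $\gamma$ in a sharp way. There are none for $\gamma<0$. For $\gamma=0$ the known ones have infinite energy and exist for all times. For $\gamma>0$ they exist, have finite energy, and blow up in finite time.

This blow-up is driven by the flux of energy from infinity. It is not a singularity of the energy-conserving solution, which is unique and global \cite{MW}. Theorem \ref{stab} shows that, for hard spheres, a flux of the self-similar size determines the shape of the solution at the blow-up time, whatever the initial datum.

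Two questions are not answered here. Uniqueness and stability are proved only for hard spheres in three dimensions; the proof of Lemma \ref{quad} uses that kernel explicitly. Also, we have assumed throughout that $b$ is integrable. The constant $\Lambda$ remains finite for inverse power laws without angular cutoff, and we expect Theorems \ref{tail} and \ref{exist} to hold for them as well.

\begin{thebibliography}{99}

\bibitem{BZ} A.~M. Balk and V.~E. Zakharov, \emph{Stability of weak-turbulence Kolmogorov spectra}, Amer. Math. Soc. Transl. Ser. 2, 182 (1998), 31--81.

\bibitem{BM} E.~Ben-Naim and J.~Machta, \emph{Stationary states and energy cascades in inelastic gases}, Phys. Rev. Lett. 94 (2005), 138001.

\bibitem{BC1} A.~V. Bobylev and C.~Cercignani, \emph{Self-similar solutions of the Boltzmann equation and their applications}, J. Stat. Phys. 106 (2002), 1039--1071.

\bibitem{BC2} A.~V. Bobylev and C.~Cercignani, \emph{Self-similar solutions of the Boltzmann equation for non-Maxwell molecules}, J. Stat. Phys. 108 (2002), 713--717.

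\bibitem{CK} M.~Cannone and G.~Karch, \emph{Infinite energy solutions to the homogeneous Boltzmann equation}, Comm. Pure Appl. Math. 63 (2010), 747--778.

\bibitem{Ca} T.~Carleman, \emph{Sur la th\'eorie de l'\'equation int\'egrodiff\'erentielle de Boltzmann}, Acta Math. 60 (1933), 91--146.

\bibitem{EHH} M.~H. Ernst, K.~Helles{\o}e and E.~H. Hauge, \emph{Nonunique solutions of kinetic equations}, J. Stat. Phys. 27 (1982), 677--691.

\bibitem{GPV} I.~M. Gamba, V.~Panferov and C.~Villani, \emph{On the Boltzmann equation for diffusively excited granular media}, Comm. Math. Phys. 246 (2004), 503--541.

\bibitem{GR} I.~S. Gradshteyn and I.~M. Ryzhik, \emph{Table of Integrals, Series, and Products}, 7th ed., Academic Press, 2007.

\bibitem{JSWZZ} N.~Jiang, F.~Shao, D.~Wei, Z.~Zhang and K.~Zhou, \emph{On blow-up for the cut-off Boltzmann equation with very hard potentials}, arXiv:2611.02970.

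\bibitem{Ko} J.~Korevaar, \emph{Tauberian Theory: A Century of Developments}, Springer, 2004.

\bibitem{Lu} X.~Lu, \emph{Conservation of energy, entropy identity, and local stability for the spatially homogeneous Boltzmann equation}, J. Stat. Phys. 96 (1999), 765--796.

\bibitem{LW} X.~Lu and B.~Wennberg, \emph{Solutions with increasing energy for the spatially homogeneous Boltzmann equation}, Nonlinear Anal. Real World Appl. 3 (2002), 243--258.

\bibitem{MM} S.~Mischler and C.~Mouhot, \emph{Cooling process for inelastic Boltzmann equations for hard spheres, Part II: Self-similar solutions and tail behavior}, J. Stat. Phys. 124 (2006), 703--746.

\bibitem{MW} S.~Mischler and B.~Wennberg, \emph{On the spatially homogeneous Boltzmann equation}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 16 (1999), 467--501.

\bibitem{MYZ} Y.~Morimoto, T.~Yang and H.~Zhao, \emph{Convergence to self-similar solutions for the homogeneous Boltzmann equation}, J. Eur. Math. Soc. 19 (2017), 2241--2267.

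\bibitem{Po} A.~Ya. Povzner, \emph{On the Boltzmann equation in the kinetic theory of gases}, Mat. Sb. 58 (1962), 65--86.

\bibitem{TV} G.~Toscani and C.~Villani, \emph{Probability metrics and uniqueness of the solution to the Boltzmann equation for a Maxwell gas}, J. Stat. Phys. 94 (1999), 619--637.

\bibitem{We} B.~Wennberg, \emph{An example of nonuniqueness for solutions to the homogeneous Boltzmann equation}, J. Stat. Phys. 95 (1999), 469--477.

\bibitem{Wi} N.~Wiener, \emph{Tauberian theorems}, Ann. of Math. 33 (1932), 1--100.

\end{thebibliography}
\end{document}
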